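\documentclass[12pt]{amsart}
\usepackage{amssymb,latexsym,amsmath,amsthm}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}

\newcommand{\F}{\mathbb{F}}
\newcommand{\fq}{\mathbb{F}_q}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\fix}{fix}
\DeclareMathOperator{\fpr}{fpr}
\DeclareMathOperator{\ld}{ld}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}

\title[A uniform gap for value sets]{A uniform gap for value sets of polynomial maps over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

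\begin{document}

\begin{abstract}
We prove that a polynomial map of $\fq^n$ whose leading forms have no common zero is, in large characteristic, either a permutation or omits at least $c_nq^n$ values, where $c_n>0$ is independent of the degree. This gives an analogue in every dimension of the uniform bound of Guralnick and Wan for univariate polynomials.
\end{abstract}

\maketitle

\section{Introduction}

Let $\fq$ denote the field with $q$ elements and let $p$ be its characteristic. For a polynomial map $f:\fq^n\to\fq^n$, we write $V_f$ for its image, the {\it value set} of $f$. A basic question is how close $|V_f|$ can come to $q^n$ when $f$ is not a permutation. For a univariate polynomial of degree $d$ there are two classical answers. Wan \cite{W1} showed that at least $(q-1)/d$ values are omitted. Guralnick and Wan \cite{GW}, building on the asymptotic formula of Cohen \cite{Co}, showed that $|V_f|\leq (47/63)q+O_d(\sqrt q)$ if $p\nmid d$. The second result is much stronger for large $q$, since the omitted proportion does not decay with the degree.

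Mullen, Wan and Wang \cite{MWW} extended the first result to $n$ variables: a map of degree $d$ which is not a permutation omits at least $\min\{n(q-1)/d,q\}$ values. Kosters \cite{Ko} removed the minimum, and Smith \cite{Sm} gave a version in terms of Newton polytopes. The example $(x_1,x_1x_2)$ of \cite{MWW} shows that no positive proportion can be expected unless the map is restricted, for instance to be a finite morphism. For a finite morphism with $N$ points in its general fibre, the method of \cite{GW} gives an omitted proportion of order at least $1/N$. Garzoni \cite{Ga} improved this to $1/(2\sqrt N)$ for large $N$, provided that the arithmetic and geometric monodromy groups coincide and are not a primitive Frobenius group. These bounds all tend to zero as the degree grows.

In this paper we extend the second result to $n$ variables, in large characteristic. Theorem~\ref{main} in Section~\ref{values} gives an omitted proportion which depends only on $n$. We deduce it from a statement about monodromy groups of finite morphisms, whose proof occupies Sections~\ref{groups}--\ref{covers}. Examples at the end show that the proportion must depend on $n$, and that no such bound holds for general maps in three variables, even among those which omit a positive proportion of values.

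\section{Value sets of finite polynomial maps}\label{values}

Let $f=(f_1,\dots,f_n)$, where $f_i\in\fq[x_1,\dots,x_n]$ has total degree $d_i\geq1$. Put $d=\max_i d_i$ and $N=d_1\cdots d_n$. We call $f$ {\it regular at infinity} if the leading homogeneous forms of $f_1,\dots,f_n$ have no common zero over $\overline{\F}_q$ other than the origin. This is the non-vanishing of a resultant, so it holds for a generic map with given degrees.

\begin{theorem}\label{main}
For each $n$ there is a constant $c_n>0$, and for each $n$ and $d$ there is a number $p_0(n,d)$, with the following property. Let $p>p_0(n,d)$ and let $f$ be regular at infinity. If $|V_f|<q^n$, then
\begin{equation}\label{gap}
|V_f|\leq (1-c_n)\,q^n .
\end{equation}
\end{theorem}

When $n=1$, every non-constant polynomial is regular at infinity, and (\ref{gap}) follows from \cite{GW}. In that case \cite{GW} has an explicit constant and needs only $p\nmid d$ and $q$ large. Our proof does not give explicit values of $c_n$ or $p_0$.

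For a set $\mathcal C$ of permutations, let $\delta(\mathcal C)$ be the proportion of its elements which are {\it derangements}, that is, have no fixed point. As in \cite{GW}, the problem is to bound $\delta$ on a coset of the monodromy group. We do this for all varieties of Fano type. Their definition is recalled in Section~\ref{covers}; they include projective spaces, projective toric varieties and smooth Fano varieties.

\begin{theorem}\label{mono}
For each $n$ there is a constant $\delta_n>0$ with the following property. Let $X\to Y$ be a finite surjective morphism of degree $N$ between normal complex projective varieties of dimension $n$, with $X$ of Fano type. Let $G\leq\Sym(N)$ be its monodromy group, and let $x\in\Sym(N)$ normalize $G$. Then $\delta(xG)=0$ or $\delta(xG)\geq\delta_n$.
\end{theorem}

The proof starts from the idea of Guralnick and Thompson \cite{GT} for curves: if inertia elements fix few points, then the Riemann--Hurwitz formula restricts the branch locus. In higher dimension we exploit this restriction through the minimal model program and Birkar's boundedness theorems \cite{B1,B2}, in the spirit of the work of Prokhorov and Shramov \cite{PS} on Cremona groups. Inertia elements which fix many points need a separate idea. We show that, apart from alternating groups, boundedly many of them generate a group of bounded order, and we carry this property through an induction on the dimension. Several results that we cite depend on the classification of finite simple groups.

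\begin{proof}[Proof of Theorem~\ref{main}, assuming Theorem~\ref{mono}]
Fix $d_1,\dots,d_n$. Over any field, homogenizing the $f_i$ extends a map regular at infinity to a finite morphism $\PP^n\to\PP(1,d_1,\dots,d_n)$ of degree $N$. In particular, $f$ is a finite morphism, and it is separable if $p>N$.

Consider the variety of $N$-tuples of distinct points with a common image under $f$. The group $\Sym(N)$ permutes its geometric components transitively, and the stabilizer of a component is the geometric monodromy group $G$. The maps $f$ are parametrized by a scheme of finite type over $\Z[1/N!]$. By spreading out the geometric components and using Noetherian induction, we divide this scheme into finitely many locally closed sets, on each of which the conjugacy class of $G$ is constant. A set with no point of characteristic zero involves only finitely many primes. Hence, for large $p$, the group $G$ is also the monodromy group of a map over $\C$, and Theorem~\ref{mono} applies to it.

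Let $xG$ be the Frobenius coset in the arithmetic monodromy group. The Chebotarev density theorem (see \cite{En} for the uniform version) gives
$$|V_f|=(1-\delta(xG))\,q^n+O_{n,d}(q^{n-1/2}).$$
If $\delta(xG)>0$, we obtain (\ref{gap}) with $c_n=\delta_n/2$ after increasing $p_0$.

If $\delta(xG)=0$, then $f$ is surjective by the following standard argument; compare \cite{GTZ}. Let $R$ be the integral closure of $\fq[t_1,\dots,t_n]$ in the splitting field of the system $f(\xi)=t$. Since $f$ is finite, all $N$ solutions $\xi$ lie in $R^n$. Let $\mathfrak m$ be a maximal ideal of $R$ over a point $b\in\fq^n$. Some element $y$ of the Galois group induces the $q$-th power map on $R/\mathfrak m$, and $y\in xG$. Thus $y$ fixes a solution $\xi$, whose reduction modulo $\mathfrak m$ is a rational preimage of $b$.
\end{proof}

\section{Fixed points in primitive groups}\label{groups}

For a permutation $g$ of a finite set $\Omega$, let $\fix(g)$ be its number of fixed points and put $\fpr(g)=\fix(g)/|\Omega|$. If $x$ normalizes $G$, the mean of $\fix$ on $xG$ is the number of $G$-orbits stable under $x$. For transitive $G$ the mean is $1$. In that case $\delta(xG)=0$ if and only if every element of $xG$ has exactly one fixed point.

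\begin{lemma}\label{second}
Let $G$ be transitive on $\Omega$, and let $x$ normalize $G$ and fix $\omega\in\Omega$. Then $\delta(xG)$ is at least half the proportion of elements of $xG_\omega$ which fix a second point. In particular, $\delta(xG)=0$ or $\delta(xG)\geq 1/(2|G_\omega|)$.
\end{lemma}

\begin{proof}
Since $\fix$ has mean $1$, we have
$$|G|\,\delta(xG)=\sum(\fix(y)-1)\geq\frac12\sum\fix(y),$$
where both sums run over the $y\in xG$ with $\fix(y)\geq2$. By transitivity, the last sum is $|\Omega|$ times the number of such $y$ in $xG_\omega$.
\end{proof}

Let $A$ be a primitive group on $\Omega$. By the O'Nan--Scott theorem \cite{LPS}, either $A$ is affine, or $A\leq A^*\wr\Sym(k)$ in product action on $\Omega=\Lambda^k$, with $k\geq1$ and $A^*$ primitive on $\Lambda$. In the second case, either $A^*$ is almost simple with socle $T$ and $A$ has socle $T^k$, or $A^*$ is of simple diagonal type. Twisted wreath products are included here by taking for $A^*$ the holomorph of a simple group.

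\L uczak and Pyber \cite{LP} proved that the proportion of elements of $\Sym(r)$ lying in a transitive subgroup other than $\Alt(r)$ and $\Sym(r)$ tends to zero. Fix $r_0\geq7$ such that it is less than $1/4$ for $r\geq r_0$. We say that $A$ is of {\it alternating type} if $A^*$ is almost simple with $T=\Alt(r)$, and either $r\geq r_0$ or $A^*\leq\Sym(r)$ acts on the subsets of some size $j<r/2$.

\begin{lemma}\label{alt}
If $A$ is of alternating type, then $\delta(yT^k)\geq1/16$ for every $y\in A$.
\end{lemma}

\begin{proof}
Choose a cycle of $y$ on the $k$ coordinates. As an element runs over $yT^k$, the product of its components along this cycle is uniformly distributed on a coset of $T$ in $A^*$. If this product is a derangement, so is the element. We may therefore assume that $k=1$.

If the action is not on subsets, then a point stabilizer is transitive on $r$ letters, and $\delta(yT)\geq1/2$ by the choice of $r_0$. Otherwise, we may assume that $y$ fixes a $j$-subset $J$. Let $\Gamma$ be the set of $j$-subsets meeting $J$ in $j-1$ points. The group $T_J$ is transitive on $\Gamma$ and has at most $8$ orbits on $\Gamma^2$. So on the coset $yT_J$, the number of fixed points in $\Gamma$ has mean $1$ and second moment at most $8$. By the Cauchy--Schwarz inequality it is positive with probability at least $1/8$. Now apply Lemma~\ref{second}.
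\end{proof}

\begin{lemma}\label{small}
For each $\epsilon>0$ there is a function $\phi$ with the following property. If $A$ is primitive and not of alternating type, then $\fpr(g)\leq2/3$ for all $g\neq1$ in $A$, and any $t$ elements $g\in A$ with $\fpr(g)>\epsilon$ generate a group of order at most $\phi(t)$.
\end{lemma}

\begin{proof}
Let $g_1,\dots,g_t$ be such elements and let $K$ be the group they generate. In this proof, ``bounded'' means bounded in terms of $\epsilon$ and $t$. We use the following observation twice. If a linear group on a finite vector space $M$ is generated by boundedly many elements $w_i$ with $|(w_i-1)M|$ bounded, then it has bounded order. Indeed, for each of its elements $w$, the map $w-1$ factors through a map $M/\bigcap\ker(w_i-1)\to\sum(w_i-1)M$.

Suppose that $A$ is affine on an $\F_\ell$-space $V$. Then $\fpr(g)\leq1/2$ for $g\neq1$. Viewed as a linear map of $M=V\oplus\F_\ell$, each $g_i$ satisfies $|(g_i-1)M|=1/\fpr(g_i)$, and the observation applies.

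Now let $A\leq A^*\wr\Sym(k)$. Liebeck and Saxl \cite{LS} proved that every non-identity element of a primitive group moves at least a third of the points, unless the group lies between $\Alt(r)^k$ and $\Sym(r)\wr\Sym(k)$, for some $r$ and $k$, in a product action on subsets. This applies to $A^*$. Since $|\Lambda|\geq5$, an element of $A$ which acts non-trivially on $u$ coordinates has $\fpr\leq(2/3)^u$. This proves the first assertion, and shows that $K$ involves boundedly many coordinates. We may thus assume that $|\Lambda|$ is large. Then no $g_i$ permutes the coordinates, since otherwise $\fpr(g_i)\leq1/|\Lambda|$. So it suffices to treat $A=A^*$.

Let $L$ be the socle of $A$ and put $\cE=\{w\in L:\fpr(w)\geq\epsilon^2/2\}$. For random $u\in L$, the expected proportion of points fixed by both $g_i$ and $ug_iu^{-1}$ exceeds $\epsilon^2$. Hence $g_i^{-1}ug_iu^{-1}\in\cE$ with probability at least $\epsilon^2/2$, and therefore
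\begin{equation}\label{cent}
|L:C_L(g_i)|\leq 2|\cE|/\epsilon^2 .
\end{equation}

If $\cE=\{1\}$, then $K$ centralizes a normal subgroup $L_1$ of bounded index in $L$. As $L=L_1\times C_L(L_1)$, the group $K$ acts faithfully on the bounded group $C_L(L_1)$, and we are done. This covers the diagonal type. There $L=T^j$ and $|\Lambda|=|T|^{j-1}$, and a non-identity element of $L$ with a fixed point is conjugate to some $(w,\dots,w)$. Its fixed point ratio is $|T:C_T(w)|^{1-j}$, which tends to zero as $|\Lambda|\to\infty$.

It remains to treat a large simple group $L=T$ of Lie type with $\cE\neq\{1\}$. By decomposing the permutation character, we see that each $w\in\cE$ satisfies $|\chi(w)|\geq\epsilon^2\chi(1)/4$ for some non-trivial irreducible character $\chi$. For a group over $\F_s$ and $w\neq1$, Gluck \cite{Gl} proved that $|\chi(w)|/\chi(1)=O(s^{-1/2})$. So $s$ is bounded, and $T$ is a classical group whose natural module has large dimension $r$. Let $\nu(w)$ be the least codimension of an eigenspace of a lift of $w$ to this module. We use two facts about $\nu$. First, $|\chi(w)|/\chi(1)\to0$ uniformly as $\nu(w)\to\infty$ \cite[Theorem 1.2.1]{LST}. Second, $|T:C_T(w)|\geq|T|^{c\nu(w)/r}$ for an absolute constant $c>0$ \cite[Section 6]{LT}.

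By the first fact, $\nu$ is bounded on $\cE$, so that $|\cE|\leq2^{O(r)}$. The outer automorphism group of $T$ has bounded order. By Schreier's lemma, $K\cap T$ is therefore generated by boundedly many words $w$ of bounded length in the $g_i$. By (\ref{cent}), each of them has $|T:C_T(w)|\leq2^{O(r)}$, so $\nu(w)$ is bounded by the second fact. Since $r$ is large, the relevant eigenvalue lies in the field of the module, and we may rescale it to be $1$. The observation now bounds $|K\cap T|$, and hence $|K|$.
\end{proof}

\section{Orbifold fundamental groups}\label{fund}

In this section and the next, until the final remarks, varieties are complex, normal and projective. A {\it pair} $(Y,\Theta)$ has an effective $\Q$-divisor $\Theta$ with $K_Y+\Theta$ $\Q$-Cartier. We use the terms klt, plt, dlt and lc as in \cite{KM}, and write $\ld(E;Y,\Theta)$ for the log discrepancy of a divisor $E$ over $Y$. A pair is {\it Calabi--Yau} if it is lc and $K_Y+\Theta\sim_{\Q}0$. A finite cover is {\it quasi-\'etale} if it is \'etale in codimension one.

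Let $\Delta=\sum(1-1/e_B)B$, where the $B$ are prime divisors and $e_B\in\{1,2,\dots,\infty\}$. Let $\gamma_B$ denote a small loop around $B$. The group $\pi_1(Y,\Delta)$ is the quotient of $\pi_1(Y_{\reg}\setminus\Supp\Delta)$ by the relations $\gamma_B^{e_B}=1$ for finite $e_B$. It is finitely generated. Braun \cite[Theorem 2]{Br} proved that it is finite if $(Y,\Delta)$ is klt and $-(K_Y+\Delta)$ is ample. We need two further results for divisors $\Delta$ of this form.

\begin{lemma}\label{plt}
Let $Y$ be $\Q$-factorial of Picard number one, let $(Y,\Delta)$ be dlt, and let $-(K_Y+\Delta)$ be ample. If at most one $e_B$ is infinite, then $\pi_1(Y,\Delta)$ is finite.
\end{lemma}

\begin{proof}
By Braun's theorem we may assume that $S=\lfloor\Delta\rfloor$ is a prime divisor, so that the pair is plt. Put $\Pi=\pi_1(Y,\Delta)$, $\gamma=\gamma_S$ and $U=Y_{\reg}\setminus\Supp\Delta$. We first show that $\gamma$ is central. If $\dim Y=1$, then $Y=\PP^1$ and $\Delta$ has at most two points, so this is clear.

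Otherwise, let $\Sigma\subseteq Y$ be a general complete intersection surface. The pair $(\Sigma,\Delta|_\Sigma)$ is plt, and $C=S\cap\Sigma$ is a smooth irreducible ample curve. Any analytic neighbourhood $\mathcal N$ of $C$ in $\Sigma$ contains a general member of a very ample system $|jC|$. By the Lefschetz theorem, $\pi_1(\mathcal N\cap U)\to\pi_1(U)$ is onto.

Near each point of $C$, the pair $(\Sigma,C)$ is a cyclic quotient of $\C^2$ with a coordinate axis \cite[Theorem 2.1.2]{Pr}. On this $\C^2$, the plt condition allows at most one further branch of $\Delta$, smooth and transverse to the axis, because all coefficients are at least $1/2$. So the local fundamental groups of $\Sigma\cap U$ along $C$ are abelian. Take for $\mathcal N$ the union of small neighbourhoods of the finitely many special points and a tube around the rest of $C$. The loop $\gamma$ is central in the group of each piece. By van Kampen's theorem it is central in $\pi_1(\mathcal N\cap U)$, and hence in $\Pi$.

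The quotient $\Pi/\langle\gamma\rangle=\pi_1(Y,\Delta-S)$ has finite order $k$, by Braun's theorem. Suppose that $\gamma$ has infinite order. The transfer $\Pi\to\langle\gamma\rangle\cong\Z$ sends $\gamma$ to $k$ and kills the other $\gamma_B$, which are torsion. On a general complete intersection curve $C_1$, the loops around the points of $C_1\cap\Supp\Delta$ sum to zero in homology. This gives $k(S\cdot C_1)=0$, a contradiction.
\end{proof}

The next lemma also follows from a recent preprint of Braun and Figueroa \cite{BF}, based on work of Fu, Guo, Song and Wang \cite{FGSW}, where $\pi_1(Y,\Delta)$ is shown to be virtually abelian without the bigness assumption. We give a proof from published results in the case that we need.

\begin{lemma}\label{cy}
Let $(Y,\Delta)$ be a klt Calabi--Yau pair with $\Delta$ big. Then every finite quotient of $\pi_1(Y,\Delta)$ has a nilpotent subgroup whose index and class are bounded in terms of $(Y,\Delta)$.
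\end{lemma}

\begin{proof}
The index one cover of $(Y,\Delta)$ has ramification indices $e_B$ and trivial canonical class. By the decomposition theorem \cite[Theorem 1.5]{HP}, it has a quasi-\'etale cover $P=P_0\times\cdots\times P_k$, where $P_0$ is abelian and each other factor is an irreducible Calabi--Yau or symplectic variety. For $j\geq1$, every quasi-\'etale cover $F$ of $P_j$ has the following properties \cite[Sections 6 and 8]{GKP2}. It has dimension at least $2$, stable tangent sheaf, and no non-zero vector fields or reflexive $1$-forms. The numbers $h^i(\cO_F)$ do not depend on the cover. If $\dim F$ is even, then $\chi(\cO_F)\neq0$. If $\dim F$ is odd, then $h^i(\cO_F)=0$ for $0<i<\dim F$.

By \cite[Theorem 1.5]{GKP1}, we can choose a quasi-\'etale cover $Z\to P$, Galois over $Y$, all of whose quasi-\'etale covers are \'etale. It suffices to consider the groups $\Gal(Z'/Y)$ with $Z'\to Z$ \'etale. Let $F_j$ be a component of a general fibre of $Z\to\prod_{i\neq j}P_i$, and let $Q_j$ be the image of $\pi_1(F_j)$ in $\Gal(Z'/Z)$. The group $\pi_1(Z_{\reg})$ has finite index in $\prod_j\pi_1(P_{j,\reg})$, and its intersections with the factors map onto the $Q_j$. So the $Q_j$ commute, and their product has bounded index in $\Gal(Z'/Y)$. It is enough to prove the assertion for each $Q_j$.

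The group $Q_0$ is abelian. Fix $j\geq1$ and write $F=F_j$ and $Q=Q_j=\Gal(F'/F)$, where $F'$ is a component of the preimage of $F$ in $Z'$. If $\dim F$ is even, then $Q=1$, since $\chi(\cO_{F'})=|Q|\chi(\cO_F)$. Assume that $\dim F$ is odd.

The ramification divisor of $Z\to Y$ is big, so one of its components $R$ dominates $\prod_{i\neq j}P_i$. Let $\sigma$ be an element of prime order $\ell$ in the inertia group of $R$. We claim that $\sigma$ preserves $F$. Write $T_Z=\bigoplus\cF_i$ according to the factors of $P$. For $i\neq j$ the sheaf $\cF_i$ is trivial on $F$, while $\cF_j$ restricts to $T_F$. Hence there are no non-zero maps between $\cF_i$ and $\cF_j$ in either direction, and the projector $\pi$ onto $\cF_j$ is central in $\operatorname{End}(T_Z)$. So $\sigma\pi\sigma^{-1}$ induces an idempotent endomorphism of $\cF_j$. It is non-zero, because $\sigma$ fixes the non-zero space $\cF_j\cap T_R$ at a general point of $R$. By the stability of $T_F$ it is the identity. Thus $\sigma$ preserves the foliation $\cF_j$. Since $F$ passes through a general point $z$ of $R$, the claim follows. Moreover, $\sigma$ acts on $T_zF$ as a pseudo-reflection, so it multiplies the volume form of $F$ by some $\zeta\neq1$.

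Lift $\sigma$ to an element $\sigma'$ of order $\ell$ which fixes a point of $F'$ over $z$. Each $y\in Q\sigma'$ has Lefschetz number $1-\zeta^{-1}\neq0$ on $H^*(F',\cO_{F'})$. By the Lefschetz theorem for automorphisms of finite order of singular projective varieties \cite{BFQ}, $y$ has a fixed point on $F'$. As $Q$ acts freely, it follows that $y^\ell=1$.

Each point of $F'$ above the fixed locus $F^\sigma$ is fixed by exactly one element of $Q\sigma'$. The $Q$-conjugacy class of this element depends only on the connected component of $F^\sigma$ below the point. So $Q\sigma'$ consists of at most $c$ classes, where $c$ is the number of these components, and some $y$ has $|C_Q(y)|\leq c$. Finally, a finite group with an automorphism of prime order $\ell$ having at most $c$ fixed points has a nilpotent subgroup whose index and class are bounded in terms of $\ell$ and $c$ \cite[Corollary 5.4.1]{Kh}.
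\end{proof}

\section{Covers of varieties of Fano type}\label{covers}

A variety $Y$ is of {\it Fano type} if there is a klt Calabi--Yau pair $(Y,\Xi)$ with $\Xi$ big. A {\it contraction} is a surjective morphism with connected fibres. We use the following facts for $Y$ of Fano type and of dimension at most $n$. For the first three, see \cite{BCHM}, \cite[Section 2]{PSh} and \cite[Section 2]{B1}.

\begin{enumerate}
\item[(F1)] The base and the general fibre of a contraction of $Y$ are of Fano type.
\item[(F2)] Let $(Y,\Theta)$ be Calabi--Yau. Any finite set of exceptional divisors with $\ld(E;Y,\Theta)<1$ is the set of exceptional divisors of a birational morphism $Y_1\to Y$, with $Y_1$ $\Q$-factorial and of Fano type. Extracting suitable divisors of log discrepancy $0$, we can make the pulled back pair dlt.
\item[(F3)] Let $Y$ be $\Q$-factorial and let $(Y,\Delta)$ be dlt with $K_Y+\Delta$ not pseudo-effective. Then a $(K_Y+\Delta)$-minimal model program ends with a Mori fibre space. It preserves Fano type and the dlt property, and does not decrease log discrepancies.
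\item[(F4)] Let $\Gamma\subset[0,1]$ satisfy the descending chain condition and have closure in $\Q$. There is $m=m(n,\Gamma)$ such that, if $D$ has coefficients in $\Gamma$ and $D\leq\Theta'$ for some Calabi--Yau pair $(Y,\Theta')$, then $D\leq\Theta$ for an lc pair with $m(K_Y+\Theta)\sim0$. This is \cite[Theorem 1.8]{HLS}, applied on a small $\Q$-factorialization. It extends \cite[Theorem 1.7]{B1}.
\item[(F5)] For fixed $\eta>0$, the varieties $Y$ for which $(Y,\Xi)$ can be chosen with all log discrepancies at least $\eta$ form a bounded family. So do the Fano varieties with all log discrepancies at least $\eta$ \cite[Theorem 1.1 and Corollary 1.2]{B2}.
\end{enumerate}

If $Y$ lies in a bounded family and $m(K_Y+\Theta)\sim0$ with $m$ fixed, then $\Theta$ has bounded degree. Generic topological triviality \cite{Ve} then gives one more fact.

\begin{enumerate}
\item[(F6)] For such pairs there are only finitely many possibilities for the group $\pi_1(Y_{\reg}\setminus\Supp\Theta)$, together with the conjugacy classes of the loops $\gamma_B$ labelled by the coefficients of $\Theta$.
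\end{enumerate}

A {\it $G$-cover} $Z\to Y$ is the normalization of $Y$ in a Galois extension of its function field with group $G$. It induces a $G$-cover of each birational model of $Y$. Each prime divisor $B$ over $Y$ has a cyclic inertia group $I_B\leq G$, defined up to conjugacy.

Let $\cS\subseteq G$ be a subset invariant under conjugation. For a cyclic subgroup $I$, put $I^0=\langle I\cap\cS\rangle$ and
$$a(I)=\frac1{|I|}\quad\text{if } I^0=1,\qquad a(I)=\frac{5}{6\,|I:I^0|}\quad\text{if } I^0\neq1 .$$
In both cases $a(I)$ is the larger of the two expressions. Define
$$D_Y=\sum_{B\subset Y}(1-a(I_B))\,B .$$
The non-zero coefficients of $D_Y$ are at least $1/6$.

\begin{definition}
The cover is $\cS$-admissible if $Y$ is of Fano type and $D_Y\leq\Theta$ for some Calabi--Yau pair $(Y,\Theta)$.
\end{definition}

Admissibility is preserved by the steps of a minimal model program, on pushing $\Theta$ forward. It is also preserved by an extraction as in (F2), on pulling back $K_Y+\Theta$, provided that each extracted divisor has $\ld(E;Y,\Theta)\leq a(I_E)$. Both operations preserve a relation $m(K_Y+\Theta)\sim0$.

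\begin{lemma}\label{compl}
There are $m=m(n)$ and $\tau=\tau(n)>0$ with the following property. If $Y$ is of Fano type, $\dim Y\leq n$, and $(1-\tau)D_Y\leq\Theta'$ for some Calabi--Yau pair $(Y,\Theta')$, then the cover is $\cS$-admissible, and we can choose $\Theta$ with $m(K_Y+\Theta)\sim0$.
\end{lemma}

\begin{proof}
Let $\Phi=\{1-1/e,\ 1-5/(6e):e\geq1\}$, and take $m$ from (F4) for the set $\Gamma=\{(1-1/j)\theta:j\geq1,\ \theta\in\Phi\}$. Since $\Phi$ accumulates only at $1$, there is a $j$ such that no interval $[(1-1/j)\theta,\theta)$ with $\theta\in\Phi$ contains a multiple of $1/m$. Put $\tau=1/j$ and apply (F4) to $(1-\tau)D_Y$.
\end{proof}

Let $Y\to W$ be a contraction, and let $Z\to W'\to W$ be the Stein factorization. Let $G_1$ be the kernel of the action of $G$ on $W'$. Then $W'\to W$ is a $G/G_1$-cover, and a general fibre $F'$ of $Z\to W'$ is a $G_1$-cover of a general fibre $F$ of $Y\to W$.

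\begin{lemma}\label{fib}
If $Z\to Y$ is $\cS$-admissible, then $F'\to F$ is admissible for $\cS\cap G_1$, and $W'\to W$ is admissible for the image of $\cS$ in $G/G_1$.
\end{lemma}

\begin{proof}
For the fibre, use (F1) and restrict $\Theta$; the inertia groups of horizontal divisors are unchanged.

For the base, let $P$ be a prime divisor of $W$. Choose a prime divisor $B$ of $Y$ which dominates $P$, and let $\mu$ be its multiplicity in the pullback of $P$. The image of $I_B$ in $G/G_1$ is a subgroup of $I_P$ of index dividing $\mu$. Hence $|I_P|\leq\mu|I_B|$ and $|I_P:I_P^0|\leq\mu|I_B:I_B^0|$, so that $a(I_B)/\mu\leq a(I_P)$.

For small rational $t>0$, the pair $(Y,(1-t)\Theta+t\Xi)$ is klt and Calabi--Yau. By Ambro's canonical bundle formula \cite[Theorem 4.1 and its proof]{Am}, there is a klt Calabi--Yau pair $(W,\Theta_W)$ whose coefficient along each $P$ is at least one minus the log canonical threshold over the generic point of $P$. This threshold is at most $(a(I_B)+t)/\mu\leq a(I_P)+t$. Thus $\Theta_W\geq(1-6t)D_W$, and Lemma~\ref{compl} applies.
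\end{proof}

We first study the case $\cS=\emptyset$. Here $K_Z$ is the pullback of $K_Y+D_Y$.

\begin{lemma}\label{dich}
For an $\emptyset$-admissible $G$-cover of dimension $n\geq1$, one of the following holds.
\begin{enumerate}
\item[(a)] The group $G$ has a normal nilpotent subgroup whose index, class and number of generators are bounded in terms of $n$.
\item[(b)] Some admissible birational model has a contraction $Y\to W$, with $\dim W<n$, such that $F'$ is a Fano variety with canonical singularities.
\end{enumerate}
In case (b), $G_1$ acts faithfully on $H^0(F',-jK_{F'})$, where $j$ and the dimension of this space are bounded in terms of $n$.
\end{lemma}

\begin{proof}
Choose $\Theta$ by Lemma~\ref{compl} and pass to a $\Q$-factorial dlt model. Then $(Y,D_Y)$ is klt. Extract the finitely many exceptional divisors $E$ with $\ld(E;Y,D_Y)<1/|I_E|$. This preserves admissibility. On the new model $Y_1$, the divisor $K_{Y_1}+D_{Y_1}$ is at most the pullback of $K_Y+D_Y$. After replacing $Y$ by $Y_1$, we therefore have
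\begin{equation}\label{can}
\ld(E;Y,D_Y)\geq1/|I_E|\quad\text{for all divisors $E$ over $Y$}.
\end{equation}
A divisor over $Z$ lying above $E$ has log discrepancy $|I_E|\ld(E;Y,D_Y)$. So (\ref{can}) says that $Z$ has canonical singularities.

If $D_Y=\Theta$, then $(Y,\Theta)$ is klt with log discrepancies at least $1/m$, and $\Theta\sim_{\Q}-K_Y$ is big. The group $G$ is a quotient of $\pi_1(Y,\Theta)$. By (F5) and (F6), there are finitely many possibilities for the latter group, and Lemma~\ref{cy} gives (a).

If $D_Y\neq\Theta$, then $K_Y+D_Y$ is not pseudo-effective. The program (F3) preserves (\ref{can}) and ends with $-(K_Y+D_Y)$ ample over some $W$ of smaller dimension. This gives (b). The last assertion follows from (F5).
\end{proof}

The next lemma is the one which excludes large Frobenius complements.

\begin{lemma}\label{affine}
Let $G=V\rtimes H$, where $V$ is a faithful irreducible $\F_\ell H$-module. If there is an $\emptyset$-admissible $G$-cover of dimension $n$, then $|H|$ is bounded in terms of $n$.
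\end{lemma}

\begin{proof}
We use induction on $n$; there is no such cover when $n=0$. Note that $V$ is the Fitting subgroup of $G$ and its only minimal normal subgroup. So case (a) of Lemma~\ref{dich} bounds $|H|$. In case (b), if $G_1=1$, we apply the induction hypothesis to $W'\to W$, using Lemma~\ref{fib}.

Otherwise $V\leq G_1$. The direct image of $\cO_Z(-jK_Z)$ on $W'$ is a $G$-equivariant sheaf of bounded rank. Since $V$ acts trivially on $W'$, this sheaf splits into eigensheaves for the characters of $V$. The characters whose eigensheaves have positive rank form a set of bounded size, stable under $H$. They generate the dual of $V$, because $V$ acts faithfully on a general fibre of the sheaf. Hence $H$ permutes this set faithfully.
\end{proof}

We now allow $\cS$ to be non-empty. Let $\lambda(G)$ be the least positive integer $\lambda$ such that $G$ has a subnormal series with at most $\lambda$ factors, each cyclic or of order at most $\lambda$. It does not increase on passing to subgroups, and $\lambda(G)\leq\lambda(G_1)+\lambda(G/G_1)$ for normal $G_1$.

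\begin{lemma}\label{length}
Suppose that, for every $t$, any $t$ elements of $\cS$ generate a group of order at most $\phi(t)$. If there is an $\cS$-admissible $G$-cover of dimension $n$, then $\lambda(G)$ is bounded in terms of $n$ and $\phi$.
\end{lemma}

\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. The hypothesis on $\cS$ passes to subgroups and quotients. By Lemma~\ref{fib}, we are done if some admissible model has a contraction $Y\to W$ with $0<\dim W<n$. We may therefore assume that every Mori fibre space below has a point as its base.

We first reduce to a single pair, by an argument taken from \cite{B1}. Choose $\Theta$ by Lemma~\ref{compl}, with $Y$ $\Q$-factorial. There are finitely many divisors with $\ld(E;Y,0)<1/m$. They have $\ld(E;Y,\Theta)=0$, since this number is a multiple of $1/m$. Extract them and run a $K_Y$-minimal model program. We reach an admissible model which is a Fano variety with log discrepancies at least $1/m$.

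By purity of the branch locus, the cover corresponds to a surjection $\pi_1(Y_{\reg}\setminus\Supp\Theta)\to G$. The condition $D_Y\leq\Theta$ involves only the images of the loops $\gamma_B$. By (F5), (F6) and the Riemann existence theorem, we may thus replace $(Y,\Theta)$ by one of finitely many pairs depending only on $n$. From now on our bounds may depend on $(Y,\Theta)$. We pass to a fixed $\Q$-factorial dlt model of this pair.

For each component $B$ of $\Theta$, put $e_B=\infty$ if its coefficient is $1$, and $e_B=|I_B:I_B^0|$ otherwise. In the second case $1/e_B\geq a(I_B)\geq1/m$. So there are finitely many possibilities for
$$\Delta=\sum(1-1/e_B)B\leq\Theta,$$
and we may regard $\Delta$ as fixed too.

Suppose that $\Delta=\Theta$. Since $D_Y\leq\Theta$, we have $I_B^0=1$ whenever $e_B$ is finite. So the cover is $\emptyset$-admissible, and Lemma~\ref{dich} applies. Case (a) bounds $\lambda(G)$. In case (b), we use induction if $\dim W>0$. If $\dim W=0$, then $G=G_1$ is a complex linear group of bounded degree, and Jordan's theorem bounds $\lambda(G)$.

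Suppose that $\Delta\neq\Theta$. Then $K_Y+\Delta$ is not pseudo-effective. After a fixed $(K_Y+\Delta)$-minimal model program, $Y$ has Picard number one, $(Y,\Delta)$ is dlt and $-(K_Y+\Delta)$ is ample.

Assume first that $\lfloor\Delta\rfloor$ has two components $S_1\neq S_2$. Then $n\geq2$, and there is a rational function $u$ with divisor $b_1S_1-b_2S_2$, where $b_1,b_2>0$. At the generic point of each component of $S_1\cap S_2$, the pair has simple normal crossings. There a weighted blow-up gives a divisor $E$ with $\operatorname{ord}_E(u)=0$ and $\ld(E;Y,\Theta)=0$. Extract these divisors by (F2). If the strict transforms of $S_1$ and $S_2$ met, they would meet in codimension two and inside some $E$. An lc pair cannot have three components of coefficient $1$ through a subvariety of codimension two. So the zeros and poles of $u$ are now disjoint, and $u$ defines a morphism onto $\PP^1$. Its Stein factorization is a contraction to a curve, and we are done.

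In the remaining case, $\pi_1(Y,\Delta)$ is finite by Lemma~\ref{plt}. The kernel of
$$\pi_1(Y_{\reg}\setminus\Supp\Theta)\longrightarrow\pi_1(Y,\Delta)$$
then has finite index, so it is finitely generated. Hence it is generated by a fixed finite set of conjugates of the elements $\gamma_B^{e_B}$. Each of these maps into a conjugate of $I_B^0$. The cyclic group $I_B^0$ is generated by at most $\phi(1)$ elements of $\cS$, one for each possible order. By the hypothesis on $\cS$, the image of the kernel in $G$ has bounded order. Therefore $|G|$ is bounded.
\end{proof}

Our last lemma is due to Fujino and Gongyo \cite[Lemma 1.1]{FG}. We recall the argument because we need the coefficients.

\begin{lemma}\label{push}
Let $h:X\to Y$ be finite and surjective of degree $N$, with $X$ of Fano type. There is a klt Calabi--Yau pair $(Y,\Xi_Y)$ with $\Xi_Y$ big, whose coefficient along each prime divisor $B$ is at least $1-o(B)/N$. Here $o(B)$ is the number of orbits of $I_B$ on the $N$ sheets.
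\end{lemma}

\begin{proof}
Let $(X,\Xi)$ be klt and Calabi--Yau with $\Xi$ big. Let $R$ be the ramification divisor of $h$, and put $\Xi_Y=h_*(\Xi+R)/N$. The coefficient of $h_*R$ along $B$ is $N-o(B)$. On the Galois closure $Z$, write the pullback of $K_X+\Xi$ as $K_Z+\Xi_Z$. The pullback of $K_Y+\Xi_Y$ is then $K_Z+|G|^{-1}\sum_g g\,\Xi_Z$. Positivity of log discrepancies is preserved by averaging, and in both directions by finite pullback \cite[Proposition 5.20]{KM}. So $(Y,\Xi_Y)$ is klt and Calabi--Yau.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mono}]
Assume that $\delta(xG)>0$. We may take $x$ to fix a point $\omega$. Put $A=\langle G,x\rangle$. We first reduce to the case where $A$ is primitive.

Choose a maximal chain of subgroups $A_\omega=A_0<\cdots<A_k=A$, and put $G_i=G\cap A_i$. Then $A_i=G_i\langle x\rangle$, and $G_i$ is transitive on $A_i/A_{i-1}$. Suppose that, for all $j>i$, the coset $xG_j$ contains no derangement of $A_j/A_{j-1}$. By descending induction, every element of $xG$ then fixes exactly one point of $A/A_i$. This cannot hold for $i=0$. So there is a largest $i$ such that $xG_i$ contains a derangement of $A_i/A_{i-1}$. For this $i$, the coset $xG$ is the disjoint union of the sets $g(xG_i)g^{-1}$ with $g\in G/G_i$. Hence $\delta(xG)$ is at least the proportion of derangements of $xG_i$ on $A_i/A_{i-1}$.

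Let $Z$ be the Galois closure. The variety $Z/G_{i-1}$ is a finite image of $X$, so it is of Fano type by Lemma~\ref{push}. Replacing $X\to Y$ by $Z/G_{i-1}\to Z/G_i$, we may assume that $A$ is primitive. As $G\neq1$ and $A/G$ is cyclic, $G$ contains the socle of $A$.

If $A$ is of alternating type, then $\delta(xG)\geq1/16$ by Lemma~\ref{alt}. Assume that it is not. By Lemma~\ref{second}, it is enough to bound $|G_\omega|$ in terms of $n$. Put
$$\epsilon=\tau(n)/6,\qquad \cS=\{g\in G: g\neq1,\ \fpr(g)>\epsilon\}.$$
Non-identity elements of $I_B^0$ have $\fpr\leq2/3$ by Lemma~\ref{small}, and elements of $I_B\setminus I_B^0$ have $\fpr\leq\epsilon$. Thus
$$\frac{o(B)}{N}=\frac1{|I_B|}\sum_{g\in I_B}\fpr(g)\leq a(I_B)+\epsilon .$$
Lemma~\ref{push} gives $\Xi_Y\geq(1-6\epsilon)D_Y$. By Lemma~\ref{compl}, the Galois closure is $\cS$-admissible. By Lemmas~\ref{small} and~\ref{length}, $\lambda=\lambda(G)$ is bounded in terms of $n$.

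If the socle of $A$ is non-abelian, then its subnormal series have no non-trivial cyclic factors. So it has order at most $\lambda^\lambda$, and $N$ is bounded.

Otherwise $G=V\rtimes H$, where $H=G_\omega$ and $V$ is an $\F_\ell$-space. The bound on $\lambda$ bounds $\dim V$. If $\cS\neq\emptyset$, then $\ell<1/\epsilon$, and again $N$ is bounded. If $\cS=\emptyset$, use Clifford's theorem to write $V$ as a direct sum of irreducible $H$-modules $V_j$. Let $H_j$ be the image of $H$ in $\mathrm{GL}(V_j)$. Each $V_j\rtimes H_j$ is a quotient of $G$, and the corresponding cover of $Y$ is $\emptyset$-admissible. By Lemma~\ref{affine}, each $|H_j|$ is bounded. Hence so is $|H|\leq\prod_j|H_j|$.
\end{proof}

{\bf Remark 1}. The constant in Theorem~\ref{main} must depend on $n$; in fact $c_n<1/n$. Identify $\fq^n$ with the set of monic polynomials of degree $n$, and let $f$ raise all roots to the $\ell$-th power, where $\ell\equiv1\pmod n$ is prime. This map is regular at infinity. Indeed, it extends to the endomorphism of the symmetric power $\PP^n$ of $\PP^1$ induced by $z\mapsto z^\ell$, for which the hyperplane at infinity is its own preimage. Let $q$ be a large prime of order $n$ modulo $\ell$. Then $z^\ell$ permutes $\F_{q^j}$ for $j<n$, so every reducible polynomial is a value. An irreducible polynomial is a value exactly when its roots are $\ell$-th powers in $\F_{q^n}$. The omitted proportion therefore tends to $(1-1/\ell)/n$.

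\smallskip

{\bf Remark 2}. For general maps in three variables, the omitted proportion can stay positive as $q\to\infty$ and yet be arbitrarily small. Let $\ell$ be an odd prime and let $E_t$ be the curve $y^2=x(x-1)(x-t)$. Multiplication by $\ell$ induces a map of the $x$-line, given by two forms $f_2,f_3\in\Z[t][u,v]$ of degree $\ell^2$ in $u,v$. Put $f=(t,f_2,f_3)$, and let $p\nmid2\ell$ and $q\not\equiv1\pmod\ell$.

Let $t\neq0,1$. If neither $E_t$ nor its quadratic twist has a rational point of order $\ell$, then the induced map permutes $\PP^1(\fq)$. Since $\gcd(\ell,q-1)=1$, the pair $(f_2,f_3)$ then permutes $\fq^2$. Otherwise, about $q/2$ points of the $x$-line are mapped to at most about $q/6$ points, and at least $q^2/3-O(q^{3/2})$ values are omitted.

The second case occurs when Frobenius has an eigenvalue $1$ or $-1$ on $E_t[\ell]$. The geometric monodromy group of $E_t[\ell]$ is $\mathrm{SL}_2(\F_\ell)$ \cite{Ig}, and each of these eigenvalues occurs for a proportion $1/(\ell-1)$ of the matrices of determinant $q$. Hence, as $q\to\infty$,
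$$\frac{1}{3(\ell-1)}-o(1)\ \leq\ 1-\frac{|V_f|}{q^3}\ \leq\ \frac{2}{\ell-1}+o(1).$$

\smallskip

{\bf Remark 3}. Some condition on the characteristic is needed even for $n=1$. If $q$ is a power of $s$, then $x^s+x^{s-1}$ omits exactly $q/s$ values \cite{CM}. We do not know whether (\ref{gap}) holds for large $q$ under the sole assumption $p\nmid d_1\cdots d_n$.

\end{document}
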